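\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\conj}{conj}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\diag}{diag}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\tO}{\tilde O}
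\newcommand{\one}{\mathbf{1}}

\title[A counterexample to Gromov's injectivity radius conjecture]{A counterexample to Gromov's conjecture on scalar curvature and injectivity radius}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\begin{abstract}
Green's inequality bounds the injectivity radius of a closed manifold in terms of its scalar curvature. Gromov conjectured a sharp topological refinement, according to which product metrics are optimal on $\Sp^m\times\T^k$. We disprove it: there is $\delta>0$ such that, for every large $m$ and suitable $k$, the manifold $\Sp^m\times\T^k$ has a metric with injectivity radius greater than $\pi$ and scalar curvature greater than $(1+\delta)m(m-1)$. We first build a Finsler counterexample by a Hamiltonian deformation of the round sphere. We then make it Riemannian by adding a torus of high dimension.
\end{abstract}

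A positive lower bound on the scalar curvature limits the length over which all geodesics can be minimizing. The first result of this kind is due to Green.

\begin{theorem}[\cite{Green}]\label{green}
A closed manifold $(M^n,g)$ with $\scal_g\geq n(n-1)$ satisfies $\inj_g\leq\conj_g\leq\pi$.
\end{theorem}

Topology should lower the constant. The product of the unit sphere $\Sp^m$ with a large flat torus $\T^k$ has injectivity radius $\pi$, but its scalar curvature is only $m(m-1)$. Gromov conjectured that this loss cannot be avoided.

\begin{conjecture}[{\cite[1.A]{GromovInj}}]\label{conj}
Let $(M^{m+k},g)$ be complete. Assume that some class in $H_k(M)$ has no nonzero multiple represented by a closed oriented manifold of positive scalar curvature. Then
\[\inf\scal_g\cdot\conj_g^2\leq\pi^2m(m-1).\]
\end{conjecture}

The basic example is $M=\Sp^m\times\T^k$ with the class of the torus (see \cite{BiZhu} for the hypothesis in all dimensions). Gromov also states the weaker inequality for the injectivity radius of the universal cover. For noncompact $M$ he predicts the constant $(m-1)(m-2)$.

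The known results all point towards the conjecture. Gromov \cite{GromovInj} proved the injectivity radius version under an upper bound on the sectional curvature, with restrictions on spin and dimension. Richard \cite{Richard} obtained $\inj_g\leq2\pi/n$ on $\Sp^2\times\T^{n-2}$ and on related open manifolds, for $\scal_g\geq n(n-1)$ and $n\leq7$, and asked whether products are optimal. For open $3$-manifolds, Ge and Li \cite{GeLi} extended his bound to the conjugate radius and Liu \cite{Liu} reached the sharp constant. Liu's Theorem 1.2, applied to the spheres constructed by Zhu \cite{Zhu}, also gives the sharp constant on $\Sp^2\times\T^{n-2}$ for $n\leq7$. In all dimensions, Li \cite{Li} proved the noncompact case $k=0$ when the Ricci curvature is nonnegative.

We show that the conjecture is false, already for the injectivity radius of the basic example.

\begin{theorem}\label{main}
There are $\delta>0$ and $m_0$ with the following property. For every $m\geq m_0$ there are an integer $k$ and a smooth Riemannian metric $g$ on $\Sp^m\times\T^k$ such that
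\[\inj_g>\pi\qquad\text{and}\qquad\scal_g>(1+\delta)\,m(m-1).\]
\end{theorem}

Taking products with long circles or with $\R$, we get the same failure for all larger $k$, and for the noncompact form of the conjecture with these $k$.

The proof has two independent parts. Both use Perelman's invariant \cite{Perelman}
\[\lambda(g)=\lambda_1(-4\Delta_g+\scal_g),\]
which plays the role of the torus-stabilized scalar curvature of \cite{Gromov4,GromovInj}. The first part says that, at the price of a torus factor, the injectivity radius and the scalar curvature may be measured in two different metrics. The smaller of the two may even be Finsler.

\begin{theorem}\label{real}
Let $N$ be a closed manifold with a reversible Finsler metric $F$ and a Riemannian metric $g$ such that $F\leq|\cdot|_g$. Let $0<\ell<\inj_F$ and $\sigma<\lambda(g)$. Then for some $k$ there is a Riemannian metric on $N\times\T^k$ with $\inj>\ell$ and $\scal>\sigma$.
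\end{theorem}

If $F$ is the round metric on $\Sp^m$, Llarull's argument \cite{Llarull} gives $\lambda(g)\leq m(m-1)$. The second part shows that this bound does not extend to Finsler spheres with the same injectivity radius.

\begin{theorem}\label{finsler}
There is $\delta>0$ such that, for every large $m$, the sphere $\Sp^m$ carries a reversible Finsler metric $F$ and a Riemannian metric $g$ with
\[\inj_F=\pi,\qquad F\leq|\cdot|_g,\qquad\lambda(g)\geq(1+2\delta)m^2.\]
All geodesics of $F$ are closed of length $2\pi$.
\end{theorem}

The idea of Theorem \ref{finsler} is as follows. At most points of a high dimensional sphere the coordinates are distributed like a Gaussian sample. To leading order, $\lambda$ only sees the metric near these points, and only in most directions. We take $g$ slightly smaller than the round metric there and larger elsewhere. To fit $F$ under $g$, we deform the round unit cosphere bundle by Hamiltonian flows which depend on a few moments of the coordinates. The comparison then reduces to an inequality between quadratic forms on $\R^{10}$. Producing Finsler metrics with closed geodesics by such deformations is a classical device that goes back to Weinstein; see \cite{APB} for its use in systolic geometry.

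Section \ref{prelim} collects preliminary facts. Theorem \ref{real} is proved in Sections \ref{cores} and \ref{torus}. We construct $g$ in Section \ref{secg} and $F$ in Section \ref{secF}. In Section \ref{compare} we compare them and prove Theorems \ref{finsler} and \ref{main}. The computation in $\R^{10}$ is done in Appendix \ref{app}.

\section{Weighted scalar curvature and stability of the injectivity radius}\label{prelim}

Throughout, $N$ is a closed manifold. Finsler metrics are reversible, smooth away from the zero section and strongly convex. The injectivity radius at a point exceeds $\ell$ exactly when the geodesics from that point have no conjugate point up to length $\ell$ and form no loop of length at most $2\ell$. In particular, on $N$ the condition $\inj>\ell$ is open in the smooth topology. When the injectivity radius attains its minimum, Klingenberg's lemma lets us check $\inj>\ell$ with closed geodesics in place of loops.

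For a function $f$ put $\scal_h^f=\scal_h+2\Delta f-|df|^2$. On a closed manifold $\lambda(h)\geq\min\scal^f_h$, and $\scal_h^f=\lambda(h)$ when $e^{-f/2}$ is the first eigenfunction. We need two identities, which follow from the usual formulas for the scalar curvature. In dimension $m$,
\begin{equation}\label{conf}
\scal_{e^{2\omega}h}^{f+(m-1)\omega}=e^{-2\omega}\left(\scal_h^f-2\langle d\omega,df\rangle-(m-1)|d\omega|^2\right).
\end{equation}
Next let $\gamma_y$, $y\in\R^k$, be metrics on $N$, and let $v$ be the logarithm of the density of $d\vol_{\gamma_y}$ with respect to a fixed volume element. For $f=f(x)$, $w=w(y)$ and a constant $A>0$,
\begin{equation}\label{bundle}
\scal^{f+v+w}_{\gamma_y+A\,dy^2}=\scal^{f+v}_{\gamma_y}-\frac1{4A}|\partial_y\gamma|^2+\frac1A\left(2\Delta_yw-|d_yw|^2\right),
\end{equation}
where $|\partial_y\gamma|^2=\sum_i|\partial_{y_i}\gamma|^2_{\gamma_y}$.

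In the next lemma, tensors on $N\times\R^k$ and their derivatives are measured by their norms as multilinear forms, for a fixed product metric.

\begin{lemma}\label{stable}
Let $\mathcal H$ be a set of metrics on $N\times\R^d$, compact in $C^\infty_{loc}$ and uniformly equivalent to a product metric, all with $\inj>\ell$. There is $\eta>0$, independent of $k\geq d$, with the following property. If a complete metric on $N\times\R^k$ is $\eta$-close in $C^2$, on $N\times B(0,1/\eta)$, to the product of some $h\in\mathcal H$ with $\R^{k-d}$, then its injectivity radius exceeds $\ell$ along $N\times\{0\}$.
\end{lemma}

\begin{proof}
By compactness there is $c>0$ such that, for $h\in\mathcal H$, all geodesics $\gamma$ from $N\times\{0\}$ with speed at most $1+c$ and all Jacobi fields with $Y(0)=0$ satisfy
\[|Y(t)|\geq ct|Y'(0)|\quad(t\leq\ell),\qquad d(\gamma(0),\gamma(t))\geq ct|\gamma'|\quad(t\leq2\ell).\]
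For $c\leq1$ these inequalities pass to products with Euclidean spaces. The perturbation changes the Christoffel symbols and their first derivatives by $O(\eta)$. By Gronwall's lemma it changes $\gamma(t)$ by $O(\eta t)$ and $Y(t)$ by $O(\eta t|Y'(0)|)$, with constants independent of $k$. For small $\eta$ no conjugate point or loop appears.
\end{proof}

We will remove weights by the usual torus warping \cite{Gromov4}.

\begin{lemma}\label{warp}
If $(N,h)$ has $\inj_h>\ell$ and $\lambda(h)>\sigma$, then some $N\times\T^k$ has a metric with $\inj>\ell$ and $\scal>\sigma$.
\end{lemma}

\begin{proof}
Let $\scal^f_h=\lambda(h)$. The metric $h+e^{-2f/k}dy^2$ on $N\times\R^k$ has scalar curvature $\lambda(h)-|df|^2/k$. For large $k$ it has $\inj>\ell$, by Lemma \ref{stable} with $d=0$. Take the quotient by a sparse lattice.
\end{proof}

\section{Riemannian thickenings of Finsler manifolds}\label{cores}

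An \emph{$\ell$-core} is a Riemannian manifold diffeomorphic to $N\times\bar B^d$ which has strictly convex boundary, no geodesic of length at most $\ell$ with conjugate endpoints, and no closed geodesic of length at most $2\ell$.

\begin{lemma}\label{concave}
Let $W=\{\rho\leq0\}\subset N\times\R^d$ be compact, with $\nabla_z^2\rho>0$ and with convex fibers $W_x$ of nonempty interior. Let $G_{x,z}$, $(x,z)\in W$, be a smooth family of positive definite forms on $T_x^*N$. Assume that for $p\neq0$
\[\nabla_z^2G(p)<0\ \text{ on }W,\qquad\nabla_z\rho\cdot\nabla_zG(p)<0\ \text{ on }\partial W.\]
Assume also that $\max_zG_{x,z}(p)=F^*(x,p)^2$, where $F^*$ is dual to a Finsler metric with $\inj_F>\ell$. Then $(W,G^{-1}+\Lambda^{-1}dz^2)$ is an $\ell$-core for large $\Lambda$.
\end{lemma}

\begin{proof}
Constants below do not depend on $\Lambda$. A unit speed geodesic, with momentum $p$ conjugate to $x$, satisfies
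\[G(p)+\Lambda^{-1}|\dot z|^2=1,\qquad\dot x=Gp,\qquad|\dot p|\leq C|p|^2,\qquad\ddot z=-\tfrac\Lambda2\nabla_zG(p).\]
On $\partial W$ this gives $\ddot\rho\geq c|\dot z|^2-C|p||\dot z|+(c\Lambda-C)|p|^2>0$, so the boundary is strictly convex.

The maximum of $G(p)$ is attained at a unique interior point $z^*(x,p)$, smooth and homogeneous of degree $0$ in $p$. Thus $|\dot z^*|\leq C$ along a geodesic with $p\neq0$. By concavity,
\[\frac d{dt}\,\dot z\cdot(z-z^*)\geq\tfrac12|\dot z|^2+c\Lambda|p|^2|z-z^*|^2-C.\]
Since $|\dot z|\leq\sqrt\Lambda$, on a segment of length at most $2\ell$ we get
\[\int\Lambda^{-1}|\dot z|^2+|p|^2|z-z^*|^2\leq C\Lambda^{-1/2}.\]
Geodesics with $p=0$ have length $O(\Lambda^{-1/2})$. Now let $\Lambda\to\infty$ and take segments whose lengths are bounded below and at most $2\ell$. Then $G(p)\to1$ and $z-z^*\to0$ in measure. So a subsequence of the curves $(x,p)$ converges uniformly to a unit speed orbit of $\frac12F^{*2}$. A closed geodesic of length at most $2\ell$ has an iterate with length in $[\ell,2\ell]$. A sequence of these would converge to a closed $F$-geodesic of length at most $2\ell$, which is impossible.

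Suppose next that there is a sequence of segments of length at most $\ell$ with Jacobi fields $(\xi,\phi)\neq0$ vanishing at both ends. Their projections subconverge to a point or to a minimizing $F$-geodesic, so we can work in one chart of $N$. The second variation of energy gives
\[0=\int\nabla^2L\big((\xi,\dot\xi,\phi),(\xi,\dot\xi,\phi)\big)+\Lambda^{-1}|\dot\phi|^2,\qquad L(x,v,z)=\tfrac12G_{x,z}^{-1}(v).\]
The part of $\nabla^2L$ that is quadratic in $(\dot\xi,\phi)$ equals
\[G^{-1}\big(\dot\xi-(\partial_\phi G)p\big)-\tfrac12\partial^2_\phi G(p)\geq c\big(|\dot\xi|^2+|p|^2|\phi|^2\big).\]
The other terms are $O(|\xi|(|\xi|+|\dot\xi|+|p||\phi|))$. Hence $\xi\neq0$, and we normalize $\int|\xi|^2=1$. Then $\xi$ is bounded in $H^1$, so the lengths are bounded below, and $\phi$ is bounded in $L^2$. The coefficients converge boundedly in measure. By lower semicontinuity, the weak limits satisfy $\int\nabla^2L\leq0$ along the limit geodesic, with $\xi\neq0$. But $\frac12F^2=\min_zL$, and along that geodesic the minimum is attained at $z^*$. Minimizing over $\phi$ shows that the index form of $F$ is nonpositive on $\xi$. This contradicts $\inj_F>\ell$.
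\end{proof}

We apply this lemma twice.

\begin{lemma}\label{thick}
Let $F\leq|\cdot|_g$ on $N$, with $\inj_F>\ell$, and let $\eta>0$. There is an $\ell$-core $N\times\bar B^d$ which induces on $N\times\{0\}$ a metric smaller than $(1+\eta)g$.
\end{lemma}

\begin{proof}
Embed $N$ in a Euclidean space, view covectors as vectors of this space, and let $\R^d$ be its space of quadratic forms. Put $H=F^{*2}$. For a Euclidean unit covector $p$ at $x$, define
\[A_p(q)=\big(\partial_pF^*(x,p)\cdot q\big)^2+\mu|p\wedge q|^2\]
on $T_x^*N$, and extend it by orthogonal projection. For small $\mu>0$, strong convexity and reversibility give $H(q)-A_p(q)\geq c|p\wedge q|^2$, and $A_p(p)=H(p)$. For small $\eps>0$ set
\[\psi_0(x,z)=\max_{q\in T^*_xN,\ |q|=1}\big(z(q)-H(q)+\eps|z-A_q|^2\big).\]
At $z=A_p$ the maximum is $0$. It is nondegenerate and attained only at $q=\pm p$. So $\psi_0$ is smooth near the compact set of points $(x,A_p)$. Also $\psi_0-\eps|z|^2$ is convex in $z$, and $z(p)-\psi_0(x,z)$ has maximum $H(p)$, attained at $z=A_p$.

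Mollify $\psi_0$, using a partition of unity in $x$. We obtain a smooth $\psi$ with the same convexity, close to $\psi_0$ locally uniformly and smoothly near that compact set. Put $G_{x,z}(p)=z(p)-\psi(x,z)|p|^2$. Then $\max_zG$ is smoothly close to $H$, so it defines a Finsler metric with $\inj>\ell$. At the maximizers $G$ is positive definite. On the section $z_0(x)=g_x^{-1}$ we have $G\geq g^{-1}-C\eps|p|^2$, because $g^{-1}\leq H$.

The function $\rho_0=-\log\det G$ is proper on $\{G>0\}$ and has positive definite Hessian in $z$. Choose $b$ such that the maximizers and the section lie in $\{\rho_0<b-1\}$, and let $\rho=\rho_0-b$. Replace $G$ by $G-\chi(\rho)|p|^2$. Here $\chi$ is convex, vanishes on $(-\infty,-1]$, and has $\chi(0)$ very small and $\chi'(0)$ very large. All hypotheses of Lemma \ref{concave} now hold. Identify the fibers of $W$ with balls centered at $z_0(x)$. The metric induced on the section is $G^{-1}+\Lambda^{-1}dz_0^2$, which is smaller than $(1+\eta)g$ for small $\eps$ and large $\Lambda$.
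\end{proof}

\begin{lemma}\label{flat}
Let $h'<h''$ be Riemannian metrics on $N$ with $\inj_{h'}>\ell$, and let $\eta>0$. There is an $\ell$-core $(N\times[0,T],\gamma_r+dr^2)$ with $\gamma_0=h''$ and $|\partial_r\gamma|<\eta$ at $r=0$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{concave} with $\rho=z^2-1$ and $G=(1-z^2)(h')^{-1}+z^2(h'')^{-1}$. We get an $\ell$-core $W$ with metric $h_r+dr^2$, where $h_0=h''$ and $\partial_rh_r<0$ for $0\leq r\leq r_1$. It remains to flatten the end $r=0$.

Let $\theta,r_0$ be small. Choose $b$ with
\[b(0)=0,\qquad b'>0,\qquad0\leq b''\leq\theta b'/r,\qquad b'=1\ \text{ for }r\geq r_0.\]
Since $\int_0dr/r=\infty$, we can make $b'(0)$ as small as we wish. Put $\gamma_r=h_{b(r)}$. The boundary is still strictly convex. Where $r\leq r_1$, unit speed geodesics satisfy
\begin{equation}\label{conc}
\ddot r\leq-c\,b'(r)(1-\dot r^2).
\end{equation}
So closed geodesics avoid the modified region $\{r<r_0\}$. Any other geodesic meets it in at most two intervals, one at each end. These have length $O(\sqrt{r_0})$. Indeed, on the middle half of a longer interval, concavity gives $|\dot r|\leq\frac12$. As $b'\geq r/r_0$, we get $\ddot r\leq-cr/r_0$ there, and Sturm comparison applies.

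In the modified region the sectional curvature is at most $C(1+b'')$. By \eqref{conc},
\[b''\leq C\theta\left(-\frac{\ddot r}{2r}+\frac{\dot r^2}{4r^2}\right).\]
Let $\bar r$ be a concave nondecreasing function of $r$, equal to $r$ on $[0,r_1/2]$ and constant beyond $r_1$. Along a geodesic, $\varphi=\sqrt{\bar r}$ is concave, and the bracket above is $-\ddot\varphi/\varphi$. Hardy's inequality $\int(-\ddot\varphi/\varphi)|Y|^2\leq\int|Y'|^2$ therefore gives $\int b''|Y|^2\leq C\theta\int|Y'|^2$ for fields vanishing at both ends.

Suppose that conjugate points occur within length $\ell$ for a sequence $\theta,r_0\to0$. Normalize the Jacobi fields in $L^2$ and write them in parallel frames. By the last inequality they are bounded in $H^1$, and the positive contribution of the end intervals to the curvature integral tends to $0$. The limit is a nonzero field along a geodesic of $W$ of length at most $\ell$. It vanishes at both ends and has nonpositive index form. This is a contradiction.
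\end{proof}

We now extend a core by a very negatively curved collar. Collars of this kind are used in \cite{CEG} to extend metrics without conjugate points.

\begin{lemma}\label{funnel}
An $\ell$-core $W=N\times\bar B^d$ extends to a metric on $N\times\R^d$ with $\inj>\ell$ which is a product $h_\infty+dz^2$ outside a compact set. If $d=1$ and the core has the form $\gamma_z+dz^2$, so does the extension.
\end{lemma}

\begin{proof}
Near $\partial W$ write the metric as $dr^2+h_r$, with $r\leq0$. Extend $h_r$ smoothly to $r\geq0$ so that, for $r\geq1$, it is the product of a fixed metric on $N$ with the round $\Sp^{d-1}$. For large $\kappa$ consider $dr^2+e^{2u(r)}h_r$, where $u$ is convex, $u=0$ for $r\leq0$ and $u'=\kappa$ for $r\geq\kappa^{-2}$. The shape operator of the levels is increased by $u'$ times the identity, so the levels are uniformly strictly convex. The Gauss, Codazzi and Riccati equations bound the sectional curvature by $C-\frac12u'^2$, with $C$ independent of $\kappa$.

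A geodesic meets $W$ in an interval, possibly empty. It spends time $O(1/\kappa)$ in $\{0\leq r\leq\kappa^{-2}\}$, since $\ddot r\geq c(1-\dot r^2)$ there. A Jacobi field vanishing at both ends, with $\int|Y|^2=1$, satisfies
\[\int|Y'|^2+\frac{\kappa^2}2\int_{\{r\geq\kappa^{-2}\}}|Y|^2\leq C.\]
Suppose such fields exist on segments of length at most $\ell$ for $\kappa\to\infty$. Their limit is a nonzero field on a geodesic of $W$, vanishing at both ends, with nonpositive index form. This is impossible. We fix $\kappa$ so large that no such field exists.

Choose $r_1$ so large that the levels $r\geq r_1-\ell$ have very small intrinsic curvature and no closed geodesic of length at most $2\ell$. Beyond $r_1$, let $u'$ decrease very slowly to $0$. If $d\geq2$, then let the radius of the factor $\Sp^{d-1}$ grow convexly until its slope is $1$. The end is now a product with a Euclidean end. On $\{r\geq r_1-\ell\}$ the curvature is less than $(\pi/\ell)^2$, so no conjugate points appear within length $\ell$. The function $r$ is convex, so a closed geodesic lies in $W$ or in a level $r\geq r_1$. Klingenberg's lemma gives $\inj>\ell$.
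\end{proof}

\section{Injectivity radius and scalar curvature of $N\times\T^k$}\label{torus}

The manifolds of Section \ref{cores} have very negative scalar curvature, and only their slice $z=0$ is useful. We pull them back by a map from a large torus to $\R^d$. The map is almost affine on every ball of fixed radius, yet it is close to $0$ on most of the torus.

\begin{lemma}\label{concentrate}
Let $h$ be a metric on $N\times\R^d$ with $\inj_h>\ell$, equal to $h_\infty+dz^2$ for $|z|\geq R_0$. Let $\gamma_z$ be a smooth family of metrics on $N$, constant for $|z|\geq R_0$, and let $A\geq1$. Assume that
\[h\leq\gamma_z+A\,dz^2,\qquad\lambda(\gamma_0)-\frac1{4A}\max_{N\times\{0\}}|\partial_z\gamma|^2>\sigma.\]
Then some $N\times\T^k$ has metrics $h'\leq h''$ with $\inj_{h'}>\ell$ and $\lambda(h'')>\sigma$. If $A=1$ and $h=\gamma_z+dz^2$, one can take $h'=h''$.
\end{lemma}

\begin{proof}
For $z\in\R^d$ and $\Gamma\in[0,1]^d$, let $h^{z,\Gamma}$ be the sum of $dy^2$ and the pullback of $h-dz^2$ by $y\mapsto z+(\sqrt{\Gamma_a}\,y_a)_a$. Put $h^{\infty,\Gamma}=h_\infty+dy^2$. These are positive definite and form a compact family, so their injectivity radii have a positive lower bound. For $\Gamma$ near $(1,\dots,1)$ they exceed $\ell$, by Lemma \ref{stable}. Hence there is a smooth $\chi:[0,1]^d\to(0,1]$, equal to $1$ on some cube $[1-2\eta,1]^d$, such that all the metrics $\chi(\Gamma)^{-2}h^{z,\Gamma}$ have $\inj>\ell$.

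Choose a smooth $1$-periodic function $\varphi$ with mean zero, $|\varphi'|\leq1$ and $\int_0^1\varphi'^2>1-\eta$. For small $\eps$ and large $j$, define on $\R^{dj}$
\[\Phi_a=\frac\eps{\sqrt j}\sum_{i=1}^j\varphi(y_{ai}/\eps),\qquad\Gamma_a=|d\Phi_a|^2=\frac1j\sum_{i=1}^j\varphi'(y_{ai}/\eps)^2.\]
Write $\chi=\chi(\Gamma)$ and $Z=\chi\Phi$, and set
\[h'=\chi^{-2}Z^*(h-dz^2)+dy^2,\qquad h''=\chi^{-2}\gamma_Z+(2A-1)dy^2.\]

The forms $d\Phi_a$ are orthogonal. Fix $\eps$ and let $j\to\infty$. The second and third derivatives of $\Phi$, and the first three derivatives of $\Gamma$, tend to zero uniformly as multilinear forms. On a ball of fixed radius, either $|Z|\geq R_0$ throughout or $\Phi$ is bounded independently of $j$. In both cases $h'$ is $C^2$-close, after a rotation and a dilation of the coordinates, to the product of some $\chi(\Gamma)^{-2}h^{z,\Gamma}$ with a Euclidean space. By Lemma \ref{stable}, $h'$ is a metric with $\inj>\ell$ for large $j$. Where $|Z|\leq R_0$ we have $\chi^{-2}dZ^2\leq2\,dy^2$, and so $h'\leq h''$ everywhere. The two metrics agree in the special case of the statement.

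Apply \eqref{bundle} to $h''$, with reference volume $d\vol_{\gamma_0}$ and with $f$ such that $\scal^f_{\gamma_0}=\lambda(\gamma_0)$. The sum of the first two terms is bounded below by a smooth periodic function $V(y)$ with the following properties:
\[|V|\leq C,\qquad V\geq\sigma+c\ \text{ where }|\Phi|\leq c\text{ and all }\Gamma_a\geq1-\tfrac32\eta.\]
Here $C$ and $c$ do not depend on $\eps$, provided $j$ is large. By Chebyshev's inequality, this set has relative measure $1-O(\eps^2+1/j)$ in the torus of period $\eps$. So the mean of $V$ is at least $\sigma+c/2$. The spectral gap of this torus is $4\pi^2/\eps^2$. Hence the first eigenvalue of $-\frac4{2A-1}\Delta+V$ is at least $\sigma+c/2-O(\eps^2)$, which exceeds $\sigma$ for small $\eps$. Let $e^{-w/2}$ be the eigenfunction. Then $\scal_{h''}^{f+v+w}>\sigma$. Finally, take the quotient by a sparse sublattice of $\eps\mathbb Z^{dj}$.
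\end{proof}

\begin{proof}[Proof of Theorem \ref{real}]
Choose $\eta>0$ with $\lambda((1+\eta)g)>\sigma$. Lemmas \ref{thick} and \ref{funnel} give a metric $h$ on $N\times\R^d$. Choose $\gamma_z>h|_{N\times\{z\}}$, constant for large $z$, with $\gamma_0=(1+\eta)g$. For large $A$, Lemma \ref{concentrate} applies. It gives $h'\leq h''$ on $N_1=N\times\T^{k_1}$, with $\inj_{h'}>\ell$ and $\lambda(h'')>\sigma$. After a slight enlargement of $h''$ we may assume $h'<h''$.

Now apply Lemmas \ref{flat} and \ref{funnel} to $N_1$. We get a metric $\gamma_z+dz^2$ on $N_1\times\R$ with $\inj>\ell$, with $\gamma_0=h''$, and with $\partial_z\gamma$ as small as we wish at $z=0$. Lemma \ref{concentrate} with $A=1$ gives a single metric on $N_1\times\T^{k_2}$ with $\inj>\ell$ and $\lambda>\sigma$. Lemma \ref{warp} finishes the proof.
\end{proof}

\section{A Riemannian sphere with large $\lambda$}\label{secg}

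The rest of the paper has its own notation. We use a large parameter $R$, which will be fixed independently of $m$, and put
\[\kappa=e^{-\sqrt R},\qquad\eps=e^{-R}.\]
Constants, and the symbol $O$, are independent of $R$ and $m$. We write $\tO(A)$ for $O(R^CA)$, and $o(1)$ for a quantity tending to $0$ as $R\to\infty$, uniformly in $m$. Note that $\kappa$ is smaller than every negative power of $R$ and larger than every positive power of $\eps$.

Give $\R^{m+1}$ the scalar product $\langle x,y\rangle=\frac1{m+1}\sum x_iy_i$, and let $(\Sp^m,g_0)$ be its unit sphere. A nonzero covector at $x$ is written $p=\varrho v$, with $\varrho>0$, $|v|=1$ and $v\perp x$. For a function $\phi(x,v)$ on the plane, put
\[[\phi]=\frac1{m+1}\sum_i\phi(x_i,v_i).\]
On the plane let $r^2=x^2+v^2$ and $D=v\partial_x-x\partial_v$. The derivative of $[\phi]$ along the unit speed geodesic flow is $[D\phi]$, and we write $D$ for this derivative too. The Hamiltonian vector field of $[\phi]$ on $T^*\Sp^m$ is
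\begin{equation}\label{ham}
\dot x=\varrho^{-1}\Pi\phi_v,\qquad\dot v=-\varrho^{-1}\Pi\phi_x,\qquad\dot\varrho=-[D\phi].
\end{equation}
Here $\phi_x$ stands for the vector $(\phi_x(x_i,v_i))_i$, and $\Pi$ is the projection onto $\{x,v\}^\perp$.

Let $h_q$ be the Hermite polynomials, orthonormal for the standard Gaussian expectation $\mathbb E$. They satisfy $h_q'=\sqrt q\,h_{q-1}$ and $h_q''-xh_q'=-qh_q$. The products $e_{q,j}=h_{q-j}(x)h_j(v)$, $0\leq j\leq q$, satisfy
\begin{equation}\label{rot}
De_{q,j}=c_{q,j}\,e_{q,j+1}-c_{q,j-1}\,e_{q,j-1},\qquad c_{q,j}=\sqrt{(j+1)(q-j)}.
\end{equation}
Fix a smooth cutoff $\chi$ with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $\tilde h_q=h_q\,\chi(|x|/4R)$ and $\chi_1=(1-\chi(2r/R))^2$. For $1\leq q\leq8$ define
\begin{gather*}
z_{q,j}=[e_{q,j}\,\chi(r/R)],\qquad\cT=[r^2\chi_1],\qquad\cE=\sum_{q,j}z_{q,j}^2+\cT,\\
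s_q=[\tilde h_q(x)],\qquad\cX=\sum_qs_q^2+[x^2\one_{\{|x|\geq R/4\}}].
\end{gather*}
Thus $\cE$ measures how far the pairs $(x_i,v_i)$ are from a Gaussian sample, and $\cX$ does the same for the $x_i$ alone. We have $\cT\leq2$ and $D\cE=0$, and $\sqrt\cE$ is $\tO(1)$-Lipschitz in $(x,v)$.

Suppose that $\phi=\tO(1+r^2)$ agrees on $\{r\leq R\}$ with a fixed polynomial $P$ of degree at most $8$. Expanding $P$ gives
\begin{equation}\label{mom}
[\phi]=\mathbb EP+\sum_{q,j}\mathbb E(Pe_{q,j})\,z_{q,j}+\tO(\cT)=\mathbb EP+\tO(\sqrt\cE).
\end{equation}
In particular,
\begin{equation}\label{sz}
s_q=z_{q,0}+\tO(\cT),\qquad Ds_q=\sqrt q\,z_{q,1}+\tO(\cT).
\end{equation}

From now on $z\in\R^{10}$ is the vector of the $z_{q,j}$ with $q\in\{3,5\}$. By \eqref{rot}, $Dz=Jz$ for a constant skew matrix $J$. Gaussian integration by parts gives $\mathbb E(\phi_x\psi_v-\phi_v\psi_x)=\mathbb E(\psi D\phi)$. Hence, by \eqref{ham} and \eqref{mom}, the matrix of Poisson brackets is
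\begin{equation}\label{bracket}
\{z,z\}=\varrho^{-1}\big(J+\tO(\sqrt\cE)\big).
\end{equation}
The projection $\Pi$ contributes only to the error term, since it produces averages of odd functions. Define the quadratic forms
\[\cN(z)=\tfrac12|z|^2,\qquad\cP(z)=\tfrac12\sum_{q=3,5}\big(q\,z_{q,0}^2+z_{q,1}^2\big).\]
The form $\cP$ will measure how much the round metric can be enlarged at no cost in $\lambda$. The following lemma is the source of the counterexample. It is proved in Appendix \ref{app}.

\begin{lemma}\label{linear}
There are $\eta\in(0,1)$, a vector $\tau\in\R^{10}$ whose only nonzero entries are $\tau_{3,1}$ and $\tau_{5,1}$, and a smooth family of quadratic forms $Q_t$, $0\leq t\leq1$, odd under $z_{q,j}\mapsto(-1)^jz_{q,j}$, with the following property. Let $S_t$ be the flow of $\dot z=J\nabla Q_t(z)$ and let $a=J\tau$. Then for all $z$ and all $u\in[0,1]$,
\begin{align}
\cN(S_uz)-\cN(z)+(1-\eta)\cP(z)&\geq\eta u|z|^2,\label{lin1}\\
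\cN(S_1(z+a))-\cN(z)+(1-\eta)\cP(z)&\geq\eta(1+|z|^2).\label{lin2}
\end{align}
\end{lemma}

We write $\cG_u=\cN\circ S_u-\cN$.

We next construct a weight on $\Sp^m$. For $\psi=\psi(x)$ put $\cL[\psi]=[\psi''-x\psi']$ and $\nabla[\psi]=(\psi'(x_i))_i$. Extend $\cL$ and $\nabla$ by the chain rule to functions $\varphi$ of finitely many such averages, and set
\[\cW(\varphi)=2\cL\varphi-|\nabla\varphi|^2.\]
This expression is concave in $\varphi$. Besides the $s_q$ we use two more averages:
\[t=[\psi_{2R}],\qquad t^*=[\psi_{R/4}],\qquad\text{where }\psi_L(x)=\log\big(1+e^{(x^2-L^2)/4}\big).\]

\begin{lemma}\label{weight}
There is a smooth function $\varphi$ of $s_1,\dots,s_8,t,t^*$, independent of $m$, such that $\cW=\cW(\varphi)$ satisfies, at every $(x,v)$,
\[\log(1+\cW)\geq2\sqrt\kappa\,\cX-\eps^3+(1-o(1))(3s_3^2+5s_5^2)\one_{\{\cE\leq3\kappa^2\}}.\]
\end{lemma}

\begin{proof}
Let $\psi$ be $\psi_{2R}$ or $\psi_{R/4}$, and let $\sigma=1-e^{-\psi}$. Then $\psi'=x\sigma/2$ and $x\psi'-\psi''\geq\sigma(x^2-2)/4$. Since $\psi\leq\eps^9$ for $|x|\leq2$, we have
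\[x\psi'-\psi''\geq\tfrac18\sigma x^2-\eps^9,\qquad\psi\leq\sigma x^2+\eps^9.\]
It follows that
\[-\cL t\geq\tfrac18t-2\eps^9,\qquad\cW(-t^*/2)\geq\tfrac1{32}[x^2\one_{\{|x|\geq R/4\}}]-\eps^9.\]
Also $t\leq\cT+\eps^9$, $|\nabla t|^2=\tO(t)$ and $[x^2\one_{\{|x|\geq4R\}}]\leq6t$. As in \eqref{mom}, the last bound gives $\cL s_q=-qs_q+\tO(t)$ and, with $s=(s_1,\dots,s_8)$,
\[\langle\nabla s_q,\nabla s_{q'}\rangle=q\delta_{qq'}+\tO(|s|+t)\qquad\text{for }q,q'\in\{3,5\}.\]

Put $E=s_3^2+s_5^2+E_1$, where $E_1=R^{-C_1}|s|^2+R^{C_2}t^2$. Take $C_1$ large, and then $C_2$ large. The estimates above give
\begin{align*}
-\cL E&\geq2(3s_3^2+5s_5^2)+\tfrac14E_1-o(1)E-\eps^8,\\
\tfrac14|\nabla E|^2&\leq3s_3^2+5s_5^2+o(1)E+\tO(E^{3/2}).
\end{align*}
For the second line, separate the gradient of $E_1$ using $|A+B|^2\leq(1+\frac1R)|A|^2+(1+R)|B|^2$. Let
\[\varphi_1=-\tfrac12\kappa^{1/4}\log(1+\kappa^{-1/4}E),\qquad\alpha=(1+\kappa^{-1/4}E)^{-1}.\]
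Then $\cW(\varphi_1)=-\alpha\cL E-\frac14\alpha^2|\nabla E|^2$. Since $\alpha\sqrt E\leq\kappa^{1/8}$,
\[\cW(\varphi_1)\geq\alpha\Big((1-o(1))(3s_3^2+5s_5^2)+\tfrac18E_1\Big)-\eps^8.\]
We have $\alpha\geq\kappa^{1/3}$ everywhere, and $\alpha=1-o(1)$ where $\cE\leq3\kappa^2$. Take $\varphi=(1-\frac1R)\varphi_1-\frac1{2R}t^*$. By concavity,
\[\cW\geq(1-o(1))\alpha(3s_3^2+5s_5^2)+3\sqrt\kappa\,\cX-\eps^7.\]
Each term on the right is $o(1)$, so we may take logarithms.
\end{proof}

Our Riemannian metric is
\begin{equation}\label{defg}
g=e^{-\eta\eps^2/2}(1+\cW)\,g_1,\qquad g_1=g_0+R\,(ds_3^2+ds_5^2).
\end{equation}

\begin{lemma}\label{lambda}
We have $\lambda(g)\geq e^{\eta\eps^2/2}m^2-C(R)\,m$.
\end{lemma}

\begin{proof}
In this proof constants may depend on $R$. The spherical Hessian of $[\psi]$ is the restriction of $\diag(\psi''(x_i))-[x\psi']I$. Hence our averages have bounded gradient and bounded Hessian operator norm, and $\Delta[\psi]=m\cL[\psi]+O(1)$. Also $\cW$ and $d\cW$ are bounded. For $f=m\varphi$ we get
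\[\scal^f_{g_0}\geq m^2(1+\cW)-O(m).\]
The metric $g_1$ is induced on the graph of $\sqrt R\,(s_3,s_5)$ in $\Sp^m\times\R^2$. Its second fundamental form has bounded operator norm, so its squared norm is $O(m)$. Let $\vec H$ be the mean curvature vector. The Gauss equation gives $\scal_{g_1}=m^2+|\vec H|^2+O(m)$. Moreover $\Delta_{g_1}f=\Delta_{g_0}f+\langle\vec H,\nabla^\perp f\rangle+O(m)$ and $|df|^2_{g_1}=|df|^2_{g_0}-|\nabla^\perp f|^2$. Thus
\[\scal^f_{g_1}=\scal^f_{g_0}+|\vec H+\nabla^\perp f|^2+O(m)\geq m^2(1+\cW)-O(m).\]
Now apply \eqref{conf}, whose last two terms are $O(m)$.
\end{proof}

\section{A Finsler sphere with injectivity radius $\pi$}\label{secF}

We use two Hamiltonian flows on $T^*\Sp^m$. The first spreads the allowance $\cX$ of Lemma \ref{weight} along great circles. For each $q\leq8$, the mean of $z_{q,0}^2$ over a great circle is a quadratic form in $(z_{q,j})_j$. It is positive definite by \eqref{rot}. Let $P_q$ be the quadratic form with mean zero on great circles such that $DP_q$ is this mean minus $z_{q,0}^2$. Put
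\[K^*=\sum_qP_q+R^{C_0}[xv\chi_1].\]
Note that
\[D(xv\chi_1)=(r^2-2x^2)\chi_1\geq\tfrac13r^2\chi_1-2x^2\one_{\{|x|\geq R/\sqrt{12}\}}.\]
By \eqref{sz}, $z_{q,0}^2\leq2s_q^2+\tO(\cT)$. So for large $C_0$,
\begin{equation}\label{room}
DK^*\geq c\,\cE-\tO\Big(|s|^2+[x^2\one_{\{|x|\geq R/\sqrt{12}\}}]\Big).
\end{equation}
Let $\Theta$ be the time one map of the Hamiltonian $-\kappa K^*$.

The second flow realizes the maps $S_u$. For a small constant $\theta>0$, put
\[\zeta=(\eps+|z|^2)^{1/2},\qquad u=\chi(\cE/\kappa^2)\,(\eps/\zeta^2)^\theta,\qquad K_t=u\,Q_{ut}(z).\]
Let $\Psi$ be the time one map of $K_t$. We write $\nu$ for any quantity which is $O(\eps^c)$ with $c>0$. It absorbs powers of $R$ and of $1/\kappa$. We fix $\theta$ before $R$. The constants in terms $O(\theta\,\cdot)$ do not depend on $\theta$.

\begin{lemma}\label{values}
Let $w=(x,v,\varrho)$ with $|\varrho-1|\leq2/R$. Both flows are defined at $w$. The map $\Theta$ moves $(x,v)$ by $\tO(\kappa\sqrt\cE)$, and
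\begin{align}
\varrho(\Theta w)-\varrho(w)&=\kappa DK^*+\tO(\kappa^2\cE),\label{val1}\\
\varrho(\Psi w)-\varrho(w)&=\cG_u(z)+O\big((\theta u+\nu)|z|^2\big),\label{val2}
\end{align}
where the right sides are evaluated at $w$.
\end{lemma}

\begin{proof}
The gradients of $K^*$, $DK^*$ and $\cE$ are $\tO(\sqrt\cE)$. Along the first flow $\dot\varrho=\kappa DK^*$. This gives the claims on $\Theta$.

The second flow fixes $\{\cE>2\kappa^2\}$, so assume $\cE\leq2\kappa^2$. Regard $K=K_t$ as a function of the independent variables $z$ and $\cE$. Since $\zeta(\eps/\zeta^2)^\theta\leq\eps^\theta$, we have $\zeta u=O(\nu)$. Differentiation gives
\begin{equation}\label{derK}
\begin{gathered}
K_z=u\nabla Q_{ut}(z)+O(\theta u|z|),\qquad K_{zz}=u\nabla^2Q_{ut}+O(\theta u),\\
K_{zzz}=O(\theta u/\zeta),\qquad K_\cE=O(\nu|z|),\qquad\partial_z^j\partial_\cE^iK=O(\nu\zeta^{1-j}),
\end{gathered}
\end{equation}
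the last for $i\geq1$ and $i+j\leq3$. Let $X_z$ and $X_\cE$ be the Hamiltonian fields of $z$ and $\cE$. As $Dz=Jz$ and $D\cE=0$, the flow satisfies
\begin{equation}\label{system}
\dot w=K_z\cdot X_z+K_\cE X_\cE,\quad\dot z=\{z,z\}K_z+\{z,\cE\}K_\cE,\quad\dot\varrho=z\cdot JK_z.
\end{equation}
So $w$ moves by $O(\nu)$, and $\{z,z\}=J+o(1)$ by \eqref{bracket}. Hence $|z|$ changes by a bounded factor and $u$ changes by $O(\theta u+\nu)$. Freeze $u$ at its initial value. Then
\[\dot z=uJ\nabla Q_{ut}(z)+O((\theta u+\nu)|z|),\]
and therefore $z(t)=S_{ut}z(0)+O((\theta u+\nu)|z(0)|)$. The last equation of \eqref{system} becomes $\dot\varrho=\frac d{dt}\cN(S_{ut}z(0))+O((\theta u+\nu)|z(0)|^2)$.
\end{proof}

Put $H=\varrho\circ\Psi\circ\Theta$ on $\{|\varrho-1|\leq1/R\}$. By Lemma \ref{values}, $H=\varrho+\tO(\kappa)$. The deformation is not small in $C^2$, so the convexity of its level sets needs an argument.

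\begin{lemma}\label{convex}
If $\theta$ is small and $R$ is large, then $\{H=1\}$ meets each cotangent space in a strongly convex hypersurface surrounding the origin.
\end{lemma}

\begin{proof}
Let $\xi$ be a unit covector at $x$, and let $\xi^\perp$ be its component orthogonal to $v$. We follow the curve $\sigma\mapsto(x,p+\sigma\xi)$ through the two flows. Primes denote derivatives at $\sigma=0$. We will show that
\begin{equation}\label{goal}
H'=\langle v,\xi\rangle+o(1),\qquad H''\geq\eta|\xi^\perp|^2-o(1).
\end{equation}
The first formula shows that the level set is a radial graph. Together the two formulas show that its second fundamental form is positive definite.

Third derivatives of averages are not bounded uniformly in $m$ for the Euclidean norm. We therefore measure $w''$ in the weaker norm
\[\|y\|=|y_\varrho|+\frac1{m+1}\sum_i(1+r_i)|y_i|\leq C|y|,\]
where $y_i\in\R^2$ is the component along $(x_i,v_i)$. By \eqref{ham}, the weights $1+r_i$ change by a bounded factor along our flows, so we may freeze them. Each function $\phi$ whose average enters $K^*$ or $K_t$ satisfies $|\nabla^j\phi|=\tO((1+r)^{2-j})$ for $j\leq3$. Let $X$ be the Hamiltonian field of one of these averages or of $\cE$. Let $b$ be one of these functions, or the Poisson bracket of two of them. The chain rule, \eqref{ham} and the Cauchy--Schwarz inequality give
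\begin{equation}\label{calc}
|b|+|X|=\tO(1),\quad|b'|+|X'|=\tO(|w'|),\quad|b''|+\|X''\|=\tO(|w'|^2+\|w''\|).
\end{equation}

By \eqref{calc} and Gronwall's lemma, $\Theta$ changes $w'$ and $w''$ by $\tO(\kappa)$ in their respective norms. After applying $\Theta$ we thus have $|w'|+\|w''\|=O(1)$ and
\[\varrho'=\langle v,\xi\rangle+o(1),\qquad\varrho''=|\xi^\perp|^2+o(1).\]
If $\cE>2\kappa^2$ at this point, we are done. Otherwise, by \eqref{mom}, the vectors $\partial_v(e_{q,j}\chi)$ with $q\in\{3,5\}$ have Gram matrix $\diag(j)+o(1)$. Their scalar products with $\xi^\perp$ are the $z_{q,j}'$, up to $o(1)$. Let $y$ be the value of $z'$ at this point. Then
\begin{equation}\label{bessel}
|y|\leq C,\qquad2\cP(y)\leq|\xi^\perp|^2+o(1).
\end{equation}

We now differentiate \eqref{system}. As before, $u$ and $\zeta$ denote the values at the start of the second flow. By \eqref{derK}, $K_z$ and $K_\cE$ are $O(\nu)$, and
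\[(K_z)'=K_{zz}z'+O(\nu|w'|),\qquad(K_\cE)'=O(\nu|w'|).\]
Hence
\[\dot z'=(J+o(1))K_{zz}z'+O(\nu|w'|),\qquad|\dot w'|\leq\tO(|z'|)+\nu|w'|.\]
Gronwall's lemma, applied to $|z'|+\sqrt\nu\,|w'|$, bounds $z'$. It follows that $|w'|=\tO(1)$ and
\begin{equation}\label{first}
z'(t)=S_{ut}y+O(\theta u|y|+\nu).
\end{equation}

For the second derivatives put $e=\nu(1+\zeta\|w''\|)$. By \eqref{derK} and \eqref{calc},
\[\zeta(K_z)''=K_{zz}\,\zeta z''+O(\theta u|y|^2+e),\qquad\zeta(K_\cE)''=O(e).\]
The cross terms such as $\zeta\{z,z\}'(K_z)'$ are $O(\nu)$, because $\zeta u=O(\nu)$. So
\[\zeta|\dot z''|\leq C\big(\zeta|z''|+\theta u|y|^2+e\big),\qquad\zeta\|\dot w''\|\leq\tO(1+\zeta|z''|)+O(e).\]
Initially $\zeta|z''|$ and $\zeta\|w''\|$ are $\tO(\kappa)$. The same Gronwall argument gives $\zeta\|w''\|=\tO(1)$ and
\[\zeta|z''|+\zeta|(K_z)''|=O(\theta u|y|^2)+o(1).\]

Finally, differentiate $\dot\varrho=z\cdot JK_z$ and use $|z|+|K_z|\leq C\zeta$. We get $\dot\varrho'=o(1)$. With \eqref{first} we also get
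\[\dot\varrho''=2z'\cdot J(K_z)'+z''\cdot JK_z+z\cdot J(K_z)''=2\frac d{dt}\cN(S_{ut}y)+O(\theta u|y|^2)+o(1).\]
Thus $H''\geq|\xi^\perp|^2+2\cG_u(y)-C\theta u|y|^2-o(1)$. For small $\theta$, \eqref{lin1} and \eqref{bessel} give \eqref{goal}.
\end{proof}

\begin{lemma}\label{zoll}
The hypersurface $\{H=1\}$ is the unit cosphere bundle of a reversible Finsler metric $F_0$. All geodesics of $F_0$ are closed of length $2\pi$, and $\inj_{F_0}=\pi$.
\end{lemma}

\begin{proof}
Both Hamiltonians are even under the antipodal map $(x,v)\mapsto(-x,-v)$ and odd under the reversal $v\mapsto-v$. So $\Psi\circ\Theta$ commutes with both maps. By Lemma \ref{convex}, $\{H=1\}$ defines a reversible Finsler metric which is invariant under the antipodal map.

The map $\Psi\circ\Theta$ sends the oriented characteristics of $\{H=1\}$ to those of the round cosphere bundle. Being Hamiltonian, it preserves $\oint p\,dx$, which on a characteristic is the length. So every orbit of the geodesic flow of $F_0$ is closed of length $2\pi$ and is invariant under the antipodal map. Hence every geodesic satisfies $\gamma(t+\pi)=-\gamma(t)$, and on $\mathbb{RP}^m$ every orbit has least period $\pi$. A shortest noncontractible loop in $\mathbb{RP}^m$ is a closed geodesic, so it has length $\pi$. Therefore $d(x,-x)=\pi$ for all $x$. Every geodesic is thus minimizing exactly up to length $\pi$.
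\end{proof}

\section{Injectivity radius of $\Sp^m\times\T^k$}\label{compare}

The metric $F_0$ does not lie under $g$ as it stands. We first move it by a diffeomorphism which does not commute with the antipodal map. Put
\[b(x)=\sum_{q=3,5}\frac{\tau_{q,1}}{\sqrt q}\,\tilde h_q'(x),\]
so that $b(x)v=\sum\tau_{q,1}e_{q,1}$ on $\{r\leq R\}$. The Hamiltonian $\eps\varrho[b(x)v]$ is linear in $p$. Its time one map $T$ is the cotangent lift of a diffeomorphism of $\Sp^m$. Let $F$ be the pullback of $F_0$ by this diffeomorphism. Its unit cosphere bundle is $\{H\circ T=1\}$.

\begin{lemma}\label{under}
If $\theta$ is small and $R$ is large, then $F\leq|\cdot|_g$.
\end{lemma}

\begin{proof}
Let $w=(x,v,\varrho)$ satisfy $H(Tw)=1$. We must show that $|p|_g\leq1$. All functions are evaluated at $w$ unless stated otherwise. Put $\cE_+=\cE+\eps^2$.

The flow defining $T$ moves $(x,v)$ by $\tO(\eps)$, so the function $\cE$ stays $\tO(\cE_+)$ along it. By \eqref{ham} and \eqref{mom}, along this flow
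\[\dot z=\eps\big(a+\tO(\sqrt{\cE_+})\big),\qquad\dot\varrho=\eps\varrho\big(z\cdot a+\tO(\cE_+)\big).\]
Together with Lemma \ref{values}, this shows that $\varrho=1+\tO(\cE_+)$ at every stage. It follows that
\[\varrho(Tw)-\varrho=\cN(z+\eps a)-\cN(z)+\tO(\eps\cE_+).\]
The map $T$ changes each $x_i$ by $\tO(\eps)(1+|x_i|)$. Since $\sqrt{12}<4$, \eqref{room} and \eqref{val1} give
\[\varrho(\Theta Tw)-\varrho(Tw)\geq c\kappa\cE-\tO(\kappa)(\cX+\eps^2).\]
Also $z(\Theta Tw)=z+\eps a+\tO(\kappa\sqrt{\cE_+})$. Let $u$ be evaluated at $\Theta Tw$. By \eqref{val2},
\[1-\varrho(\Theta Tw)\geq\cG_u(z+\eps a)-C\theta u(|z|^2+\eps^2)-\tO(\kappa^2\cE_+).\]
Adding the three estimates, we obtain
\begin{equation}\label{sum}
\begin{split}
1-\varrho\geq{}&\cN(S_u(z+\eps a))-\cN(z)-C\theta u(|z|^2+\eps^2)\\
&+c\kappa\cE-\tO(\kappa)(\cX+\eps^2).
\end{split}
\end{equation}

Choose $\theta$ with $C\theta<\eta/4$. If $\cE\leq\eps^{3/2}$, then $u=1-o(1)$ and we apply \eqref{lin2} to $z/\eps$. If $\cE>\eps^{3/2}$, then all terms of \eqref{sum} containing $\eps$ are $O(\eps^{1/4}\cE)$, and so is $\eps^2$. They are absorbed by $c\kappa\cE$, and we apply \eqref{lin1}. If moreover $\cE>3\kappa^2$, then $u=0$ and \eqref{lin1} is not needed. In all cases,
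\begin{equation}\label{final}
1-\varrho\geq\tfrac\eta2\eps^2+c\kappa\cE-\sqrt\kappa\,\cX-(1-\eta)\cP(z)\one_{\{\cE\leq3\kappa^2\}}.
\end{equation}

Let $\Gamma$ be the Gram matrix of $ds_3,ds_5$ for $g_0$, and let $\dot s=(Ds_3,Ds_5)$. The dual of $g_1$ satisfies $|v|_{g_1}^2=1-\dot s\cdot(R^{-1}+\Gamma)^{-1}\dot s$. By \eqref{defg},
\[2\log|p|_g\leq2(\varrho-1)+\tfrac\eta2\eps^2-\log(1+\cW)-\dot s\cdot(R^{-1}+\Gamma)^{-1}\dot s.\]
If $\cE>3\kappa^2$, the right side is negative by \eqref{final} and Lemma \ref{weight}. If $\cE\leq3\kappa^2$, then $\Gamma=\diag(3,5)+o(1)$ by \eqref{mom}. Lemma \ref{weight} and \eqref{sz} then give
\[\log(1+\cW)+\dot s\cdot(R^{-1}+\Gamma)^{-1}\dot s\geq2\sqrt\kappa\,\cX-\eps^3+2(1-\eta)\cP(z)-\tO(\cT^2).\]
Since $\cT^2\leq3\kappa^2\cE$, \eqref{final} again yields $|p|_g<1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{finsler}]
Fix $\theta$, and then $R$, so that Lemmas \ref{zoll} and \ref{under} hold. These choices do not depend on $m$. Put $\delta=\eta\eps^2/5$. By Lemma \ref{lambda}, $\lambda(g)\geq(1+2\delta)m^2$ for all large $m$.
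\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Theorem \ref{real} to the pair $(F,g)$ of Theorem \ref{finsler}, with
\[\sigma=(1+2\delta)m(m-1),\qquad\ell=\pi\sqrt{\frac{1+\delta}{1+2\delta}}.\]
Then multiply all lengths by $\pi/\ell$.
\end{proof}

\begin{remark}
A large torus is necessary. By Theorem \ref{green}, our examples satisfy $(m+k)(m+k-1)>(1+\delta)m(m-1)$, so $k$ grows at least linearly with $m$. The construction therefore says nothing about Conjecture \ref{conj} for $k=1$, or about its noncompact form for $k=0$. We have not estimated $\delta$, $m_0$ or $k$.
\end{remark}

\appendix
\section{A path of symplectic matrices}\label{app}

We prove Lemma \ref{linear}. Write the coordinates with even $j$ as $y=(y^0,\bar y)$, where
\[y^0=(z_{3,0},z_{5,0}),\qquad\bar y=(z_{3,2},z_{5,2},z_{5,4}).\]
Define $\xi=(\xi^0,\bar\xi)$, indexed in the same way, by
\[z_{q,j+1}=c_{q,j}\,\xi_{q,j}-c_{q,j+1}\,\xi_{q,j+2}\qquad(j\text{ even}).\]
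Then $(y,\xi)$ are canonical coordinates for the Poisson matrix $J$, and
\[2\cN=|y|^2+\xi\cdot V\xi,\qquad V=V_3\oplus V_5.\]
The flow of $\cN$ is $e^{tJ}$, and $D$ has eigenvalues $\pm i,\pm3i,\dots,\pm qi$ in degree $q$. So $V_3$ has eigenvalues $1,9$ and $V_5$ has eigenvalues $1,9,25$. The form $\cM=\cN-\cP$ is given by
\[2\cM=\sum_{q=3,5}(1-q)z_{q,0}^2+|\bar y|^2+\bar\xi\cdot\bar V\bar\xi,\qquad\bar V=(3)\oplus\begin{pmatrix}9&-\sqrt{72}\\-\sqrt{72}&13\end{pmatrix}.\]
Here $\bar\xi\cdot\bar V\bar\xi=z_{3,3}^2+z_{5,3}^2+z_{5,5}^2$ is the minimum of $\xi\cdot V\xi$ over $\xi^0$. Equivalently, $\bar V^{-1}$ is the restriction of the form $V^{-1}$ to the barred coordinates.

Let $\beta=(\beta_3,\beta_5,0)=(\sqrt2,1/\sqrt3,0)$. For $0<u\leq1$, the eigenvalues of $(I+u\beta\beta^T)\bar V$ are the solutions of $u\,\omega(\mu)=1$, where
\[\omega(\mu)=\beta\cdot\bar V(\mu-\bar V)^{-1}\beta=\frac6{\mu-3}+\frac{3\mu-15}{\mu^2-22\mu+45}.\]
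The poles of $\omega$ are the eigenvalues $11-\sqrt{76}$, $3$ and $11+\sqrt{76}$ of $\bar V$, and the residues are positive. Moreover $\omega(9)=\frac56$ and $\omega(25)=\frac{17}{22}$ are less than $1$. So for all $u\in[0,1]$ the eigenvalues satisfy
\begin{equation}\label{inter}
1<\mu_1<\mu_2<9<\mu_3<25.
\end{equation}
Fix $\gamma>0$ so small that \eqref{inter} also holds for the eigenvalues of $(1+\gamma u)U_u\bar V$, where $U_u=I+u(\beta\beta^T+\gamma I)$. From now on $\mu_i$ denotes these eigenvalues.

We use the converse of Cauchy's interlacing theorem. Let a quadratic form have simple eigenvalues $\alpha_i$, and let the numbers $\alpha'_l$ strictly interlace them. Then the $\alpha_l'$ are the eigenvalues of its restriction to the hyperplane whose unit normal has coordinates
\[n_i^2=\prod_l(\alpha_i-\alpha'_l)\Big/\prod_{l\neq i}(\alpha_i-\alpha_l)>0\]
in the eigenbasis. Apply this to $V_3^{-1}$ with $1/\mu_2$, and to $V_5^{-1}$ with $1/\mu_1$ and $1/\mu_3$. Choose the signs of the $n_i$ so that for $u=0$ we get the coordinate hyperplanes. Matching eigenbases, we obtain a smooth path of orthogonal matrices $O_u$, with $O_0=I$, such that the restriction of $O_u^TV^{-1}O_u$ to the barred coordinates is
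\[(1+\gamma u)^{-1}U_u^{-1/2}\bar V^{-1}U_u^{-1/2}.\]

For a constant $A>0$ put
\[B_u=O_u\diag\big((1+Au)I_2,\,U_u^{1/2}\big),\qquad S_u(y,\xi)=(B_uy,\,B_u^{-T}\xi).\]
This path is generated by $Q_u=\xi\cdot\dot B_uB_u^{-1}y$, which is odd in $\xi$. We have
\[2\cN\circ S_u=(1+Au)^2|y^0|^2+\bar y\cdot U_u\bar y+\xi\cdot V^u\xi,\qquad(V^u)^{-1}=B_u^TV^{-1}B_u.\]
The restriction of $(V^u)^{-1}$ to the barred coordinates is $(1+\gamma u)^{-1}\bar V^{-1}$. Hence $\xi\cdot V^u\xi\geq(1+\gamma u)\,\bar\xi\cdot\bar V\bar\xi$. As $V^u$ is positive definite, there is $c=c(A)>0$ such that
\begin{equation}\label{key}
\cG_u+\cP=\cN\circ S_u-\cM\geq u\Big(A|y^0|^2+\tfrac12(\beta\cdot\bar y)^2+c|z|^2\Big).
\end{equation}
Since $|\cG_u|\leq Cu|z|^2$ and $\cG_u+(1-\eta)\cP=(1-\eta)(\cG_u+\cP)+\eta\cG_u$, this gives \eqref{lin1} for small $\eta$.

Finally take $\tau_{q,1}=-\beta_q/c_{q,1}$. The nonzero entries of $a=J\tau$ are $a_{q,2}=\beta_q$ and $a_{q,0}$, with $a_{q,0}^2=\frac q{2(q-1)}\beta_q^2$. So
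\[\cM(a)=-\tfrac14\sum_{q=3,5}(q-2)\beta_q^2=-\tfrac34.\]
Let $(y,\xi)$ now be the coordinates of $z+a$. Expanding $\cM(z)$ around $z+a$ and using \eqref{key}, we get
\begin{align*}
\cN(S_1(z+a))-\cM(z)&\geq A|y^0|^2-C|y^0|+\tfrac12(\beta\cdot\bar y)^2+\beta\cdot\bar y+\tfrac34+c|z+a|^2\\
&\geq\tfrac14-\frac{C^2}{4A}+c|z+a|^2,
\end{align*}
where $C$ does not depend on $A$. Choosing $A$ large and then $\eta$ small gives \eqref{lin2}. \qed

\begin{remark}
This computation needs both degrees. For general $\beta_3,\beta_5$, the inequalities $\omega(9)<1$ and $\omega(25)<1$ read $\beta_3^2-\beta_5^2<2$ and $\frac3{11}\beta_3^2+3\beta_5^2<2$. The last step requires $\beta_3^2+3\beta_5^2>2$. If $\beta_3$ or $\beta_5$ vanishes, the two requirements meet exactly at their common threshold and nothing is gained.
\end{remark}

\end{document}
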